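# Compact Quantum Groups Above the Simple Classical Groups: Semigroups and Wall Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mang and Weber indexed the easy quantum groups between $U_n$ and $U_n^+$ by cyclic groups and by subsemigroups of the natural numbers. We remove the assumption of easiness and lower the bound $U_n$ to any simple classical group. More precisely, we classify all compact quantum groups between $SO_n$ and $U_n^+$ for $n=3$ and all $n\ge5$, and between $Sp_n$ and $U_n^+$ for all even $n$. This includes those above $SU_n$ for every $n\geq 2$. The symplectic list is countable, whereas the orthogonal one has the cardinality of the continuum. In even dimension the determinant produces a further family, indexed by group actions on graphs subject to a generalized semigroup condition.

## Introduction

Mang and Weber [MaWe18, MaWe19] determined the categories of two-colored pair partitions with neutral blocks, and thereby the easy quantum groups between $U_n$ and $U_n^+$. They asked for the easy quantum groups between $O_n$ and $U_n^+$, and whether non-easy ones exist between $U_n$ and $U_n^+$. We treat both questions at once, without assuming easiness and with a smaller lower bound.

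The proof has two parts. In Section 4, a variance estimate for the action of the Lie algebra determines the intertwiners between alternating tensor powers. In Sections 5 and 6 we show that all other intertwiners come from commutation relations and from relations among group-like elements. Earlier work and the origins of the methods are discussed in Section 7.

## 1. Main Results

Throughout, $K\subseteq U_n$ is either $SO_n$ with $n=3$ or $n\ge5$, or the compact symplectic group $Sp_n$ with $n\ge2$ even. Let $J$ be the matrix of its bilinear form. The quantum group $K^+$ is defined by a universal unitary matrix $v=J\bar vJ^{-1}$, and $K^*\subseteq K^+$ by the relations $abc=cba$ among the entries. For $K=SO_n$ these are $O_n^+$ and $O_n^*$. For $n=2$ we have $K=K^*=K^+$, and count it once. Semigroups may be empty, and $0\notin\mathbb N$.

Let $H\subseteq U_n^+$ have fundamental representation $v$. Let a group $\Gamma$, with a chosen element $z$, act vertex-transitively on a simple graph $\mathcal X$ with base vertex $x_0$. Define a compact quantum group $\mathbb W$ by imposing two relations on $\mathcal O(H)*\mathbb C\Gamma$:

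- The stabilizer of $x_0$ commutes with the entries of $v$. Thus $v_{gx_0}:=gvg^{-1}$ is well defined.
- The entries of $v_x$ and $v_y$ commute whenever $x$ and $y$ are adjacent.

The matrix $u:=vz$ generates a quantum subgroup of $U_n^+$.

**Cyclic data.** Take $m\in\mathbb N_0$, $k\in m\mathbb N_0$, $\Gamma=\langle z\rangle=\mathbb Z/k\mathbb Z$ and $\mathcal X=\mathbb Z/m\mathbb Z$. Given $D=-D\subseteq\mathcal X\setminus\{0\}$, let distinct $i,j$ be adjacent if $i-j\notin D$. Denote the resulting quantum group by $G(H;m,k,D)$, and put
$$I_D(H):=G(H;0,0,D\cup-D)\quad(D\subseteq\mathbb N),\qquad S_{m,k}(H):=G(H;m,k,\emptyset)\quad(m\ge1).$$

**Wall systems.** Let $W$ be the right-angled Coxeter group of $\mathcal X$, generated by involutions $s_x$ which commute for adjacent vertices. Let $W(x)$ be the subgroup generated by the $s_y$ with $y$ equal or adjacent to $x$. We call $\mathfrak w=(\Gamma,z,\delta,\mathcal X,x_0)$ a *wall system* if $\Gamma=\langle z,\delta\rangle$, $\delta^2=1$, and:

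- **(W1)** $\delta$ lies in the center of the stabilizer of $x_0$ and fixes every neighbor of $x_0$.
- **(W2)** There is a map $c:\Gamma\to W$ with $c(gh)=c(g)\cdot g(c(h))$, $c(z)=s_{x_0}$ and $c(\delta)=1$.
- **(W3)** $c(g)\in W(x_0)W(gx_0)$ whenever $gx_0$ is equal or adjacent to $x_0$.

We write $G(H;\mathfrak w)$ for the associated quantum group. If $H=O_n$, we add the relation $\det v=\delta$.

**Main Theorem 1.** *The following quantum groups lie between $K$ and $U_n^+$ and are pairwise distinct.*

1. *For $H=K^*$, $H=K^+$ and, if $n$ is even, $H=K$: the $I_D(H)$ with $D$ a subsemigroup of $(\mathbb N,+)$, and the $S_{m,k}(H)$ with $k\in2m\mathbb N_0$.*
2. *For $n\ge3$: the $S_{m,k}(SU_n)$ with $k\in nm\mathbb N_0$.*
3. *For $K=SO_n$ with $n$ odd: all $G(SO_n;m,k,D)$.*
4. *For $K=SO_n$ with $n$ even: the $G(O_n;\mathfrak w)$, one for each isomorphism class of wall systems with $\delta\ne1$.*

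**Main Theorem 2.** *Every compact quantum group $G$ with $K\subseteq G\subseteq U_n^+$ occurs in this list.*

**Corollary.**

*(a) For $n\ge3$, the compact quantum groups between $SU_n$ and $U_n^+$ are the easy ones of Mang and Weber and the $S_{m,k}(SU_n)$ with $k\in nm\mathbb N$. The latter do not contain $U_n$.*

*(b) There are countably many compact quantum groups between $Sp_n$ and $U_n^+$. For $n=3$ and $n\ge5$, there are continuum many between $O_n$ and $U_n^+$.*

## 2. Reminder on Representations and Pairings

### 2.1. Conventions

Tensor products of representations are written by juxtaposition. An irreducible representation is *large* if its dimension exceeds one. A quantum subgroup $(G,u)$ of $U_n^+$ is determined by the invariant vectors of all words in $u,\bar u$ [Wo88]. Its *projective version* $PG$ is generated by $u\bar u$ and is determined by the alternating words. Since $G$ is of Kac type, rotations of intertwiners, and partial traces over their outer legs, are intertwiners.

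### 2.2. Pairings

Put $V=\mathbb C^n$ and identify $\bar V$ with $V$ through $J$. Every pair partition gives a $K$-equivariant map, defined up to sign, which we call a *pairing*. A composition of pairings is a nonzero multiple of a pairing.

The invariant tensors of $K$ are generated by the pairings and, for $SO_n$, the determinant. The fifteen pairings of six points are linearly independent unless $K=Sp_2$ or $Sp_4$ [We46]. The invariants of $K^+$ are spanned by the non-crossing pairings [Ba96]. Those of $K^*$ are spanned by the pairings joining odd with even positions, as these form the category generated by the relation $abc=cba$ [BaVe10]. Hence $PK^+=PU_n^+$ and $PK^*=PU_n$.

The irreducible representations of $K^+$ are the common kernels $V_j\subseteq V^{\otimes j}$ of all contractions of neighboring legs. They satisfy $V_jV=V_{j-1}\oplus V_{j+1}$. We write $d_j=\dim V_j$, and $P_j$ for the projection onto $V_j$.

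The category $\mathcal S_w$ consists of the two-colored pair partitions with neutral blocks in which the color sum between the legs of each block lies in $w\mathbb Z$. By [MaWe18, MaWe19], every category of pair partitions with neutral blocks which is not contained in $\mathcal S_0$ is some $\mathcal S_w$ with $w\geq 1$.

### 2.3. Graph Products

A word $x_1\dots x_r$ in $\mathcal X$ is *reduced* if between any two occurrences of a letter there is a letter neither equal nor adjacent to it. By [CaFi17], the irreducible representations of a graph product of compact quantum groups are the products of nontrivial irreducible representations of the factors along reduced words.

## 3. Distinctness [Main Theorem 1]

**Lemma 3.1.** *Let $\mathbb W$ come from Main Theorem 1. Let $x_1\dots x_r$ be reduced, $\lambda_i$ large representations of $H$, and $g\in\Gamma$. Then $\lambda_1(v_{x_1})\cdots\lambda_r(v_{x_r})g$ has a nonzero invariant vector only if $r=0$ and $g=1$. If $H\ne O_n$, these products are exactly the irreducible representations of $\mathbb W$.*

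*Proof.* If $H\ne O_n$, every nontrivial irreducible representation of $H$ is large, and $\mathcal O(\mathbb W)$ is the crossed product of a graph product by $\Gamma$. So Section 2.3 applies.

Let $H=O_n$ and put $\delta_{gx_0}=g\delta g^{-1}$. Let $\mathcal B$ be the crossed product built from $SO_n$, $\Gamma$ and $\mathcal X$, with matrices $v'_x$. By (W1), the rule $v\mapsto v'_{x_0}\operatorname{diag}(\delta,1,\dots,1)$ defines a homomorphism $\mathcal O(\mathbb W)\to\mathcal B$ fixing $\Gamma$. It sends a coefficient of $\lambda_i(v_{x_i})$ to $f+f'\delta_{x_i}$, where $f,f'$ are functions of $v'_{x_i}$ of mean zero.

Move the factors $\delta_{x_i}$ to the right, beginning with the last. Each move applies $\delta_{x_i}$ to the letters after position $i$. The word stays reduced. Indeed, a new violating pair would have one member on each side of this cut, so its letter would be equal or adjacent to $x_i$. That letter is fixed by $\delta_{x_i}$, and the pair would have been violating before. Hence the Haar state of $\mathcal B$ vanishes on all coefficients unless $r=0$ and $g=1$. ∎

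*Proof of Main Theorem 1.* Sending $\Gamma$ to $1$ and restricting $v$ to $K$ shows $K\subseteq G$. Since $u\bar u=v\bar v$, Lemma 3.1 gives $PG=PH$. This determines $H$, except that it does not separate $K^*$ from $SU_n$.

**Families 1 and 2.** In $I_D(H)$ all powers $u^j$ are irreducible. In $S_{m,k}(H)$ the first reducible power is $u^{m+1}$, and it decomposes as $vv$ does. This recovers $m$ and separates $K^*$ from $SU_n$. Moreover, $u^j$ has an invariant vector exactly when $j\in k\mathbb N_0$.

Let $D\ne D'$ be semigroups, and let $d$ be the least number at which they differ, say $d\in D\setminus D'$. Consider $u^{d+1}\bar u^{d+1}=v_0\cdots v_dv_d\cdots v_0$. The inner part $v_1\cdots v_dv_d\cdots v_1$ has the same decomposition into reduced products $\sigma$ for $D$ and $D'$. The representation $v_0\sigma v_0$ is reducible exactly when all letters of $\sigma$ are adjacent to $0$, in which case it decomposes as $vv$ does.

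Choose a large summand of $v_dv_d$. Working outwards, cancel the two factors $v_j$ whenever $d-j\notin D$. This is possible because, by the semigroup property, such a $j$ is adjacent to all larger surviving letters. Every surviving letter $j<d$ has $d-j\in D'$, so $j\notin D'$. For this $\sigma$, therefore, $v_0\sigma v_0$ is reducible for $D'$ and irreducible for $D$. Thus $u^{d+1}\bar u^{d+1}$ has strictly more irreducible summands for $D'$.

**Family 3.** Here $v$ is the vector representation of $PG=SO_n$, and $z=v^{-1}u$. By Lemma 3.1 these determine $m$, $k$ and $D$.

**Family 4.** The element $\delta$ is the nontrivial character of $PG$. So a word $w$ in $z^{\pm1},\delta$ defines a representation $u^w$ of $G$, by substituting $u,\bar u,\delta$. In $\mathbb W$ it equals $v_{x_1}\cdots v_{x_l}w$, where $s_{x_1}\cdots s_{x_l}=c(w)$. Label its legs by the $x_i$.

Suppose a pairing is invariant. Apply the homomorphism
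$$\mathcal O(\mathbb W)\to\mathbb C[W\rtimes\Gamma],\qquad v\mapsto\operatorname{diag}(\delta,s_{x_0},s_{x_0},1,\dots,1).$$
Give the index $2$ to none, one or two of the strings, and the index $n$ to the others. It follows that $w=1$, that strings join equal labels, and that crossing strings have equal or adjacent labels. Conversely, the defining relations of $W$ are implemented by pairings which are intertwiners. By (W2), therefore, $w=1$ if and only if $u^w$ has an invariant pairing. This recovers $(\Gamma,z,\delta)$.

Put $y=wx_0$ and $\beta=u^w(u\bar u)\overline{u^w}$. Suppose $y$ is equal or adjacent to $x_0$. By (W3), the labels of $\beta$ can be rewritten as $c_1yyc_1^{-1}$ with $c_1\in W(x_0)$, keeping the two middle strings. The representation $u\bar u$ commutes with this product. So $(u\bar u\beta)^2$ has an invariant pairing in which the strings of the first $u\bar u$ cross the middle strings of the first $\beta$. If $y=x_0$, it also has one joining these legs. By the previous paragraph, such pairings exist only in these cases. This recovers $\mathcal X$. ∎

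## 4. The Projective Version

From now on, $K\subseteq G\subseteq U_n^+$ is arbitrary and $\mathfrak k$ is the Lie algebra of $K$.

**Theorem 4.1.** *We have $PG=PH$, where $H$ is $K$, $K^*$ or $K^+$, or $H=O_n$ with $K=SO_n$ and $n$ even.*

For $n=2$ this holds because $PK=PU_2^+$. So assume $n\ge3$ and $PG\ne PU_n^+$. Let $L\ge2$ be minimal such that $(u\bar u)^L$ has invariant vectors outside the span of the non-crossing pairings. Let $\Xi\neq 0$ be the space of invariant vectors orthogonal to that span.

Regard $V_j$ as a subrepresentation of an alternating word, and put $M=\operatorname{End}_G(V_L)$. For $j<L$, the space $V_j$ is irreducible in both colorings. So the partial trace of an element of $M$ onto $j<L$ consecutive legs is a multiple of $P_j$. By minimality, $\Xi$ consists of the invariant vectors killed by all contractions of cyclically neighboring legs. Consequently $\Xi$ is the traceless part of $M$, and rotation by two legs is a unitary $\operatorname{rot}:\Xi\to\Xi$.

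### 4.1. Variances

Put $t=n^2$ and $\varepsilon=1/(t-1)\le1/8$. Fix $X\in i\mathfrak k$ with $\operatorname{tr}X^2=n$. Let $X_l$ be its action on leg $l$, and $X_I=\sum_{l\in I}X_l$. For an irreducible $Q\subseteq V_j$, $j\le L$, with projection $P$ and normalized trace $\tau_Q$, define
$$\iota_Q=\tau_Q(X_{[1,j]}^2),\qquad a_Q=\tau_Q(X_1X_{[1,j]}),\qquad b_Q=\tau_Q(X_1PX_1).$$
Write $\iota_j,a_j,b_j$ for the same expressions with $Q=V_j$.

The fusion rule gives $d_{j+1}\iota_{j+1}+d_{j-1}\iota_{j-1}=nd_j(\iota_j+1)$. With $n=2\cosh\alpha$, the solution is
$$\iota_j=\coth\alpha\,\big((j+1)\coth((j+1)\alpha)-\coth\alpha\big).$$
This is convex in $j$, with increments at most $\coth\alpha$. Also
$$\iota_2=2+2\varepsilon,\qquad \tfrac12\iota_4-\iota_2=\varepsilon\,\frac{t(t+1)}{t^2-3t+1}\ge\varepsilon(1+4\varepsilon).\tag{4.1}$$

If $L\ge3$, then
$$2a_Q=\iota_Q+1-\iota_{j-1},\qquad b_Q=\varepsilon\Big(\frac{n\dim Q}{d_{j-1}}-1\Big).\tag{4.2}$$
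The first formula follows by expanding $\tau_Q(X_{[2,j]}^2)=\iota_{j-1}$. For the second, sum $\tau_Q(x_1^*Px_1)$ over a basis of $M_n$ which is orthonormal for the normalized trace. The sum is $n\dim Q/d_{j-1}$. The identity contributes $1$. Every traceless unit vector contributes $b_Q$, because $x\mapsto Px_1P$ is an intertwiner and $V_2$ is irreducible.

**Lemma 4.2.** *We have $L\le3$.*

*Proof.* Suppose $L\ge4$. Let $\tau$ be the normalized trace on $V_L$, with norm $\|\cdot\|_2$, and let $1/s$ be the least trace of a nonzero projection in $M$. Define a central self-adjoint $h\in\Xi$ by
$$\tau(SX_{[1,L]}^2)=\tau(S(\iota_L+2h))\qquad(S\in M).$$

**Step 1: A bound on $h$.** For $S\in\Xi$ the outer partial traces vanish, so $\tau(Sh)=\tau(SX_1X_L)$. Rotating by two legs gives
$$\operatorname{tr}(SX_1X_L)=\operatorname{tr}\big((\eta\otimes1)^*\,(\operatorname{rot}S)\,(1\otimes\eta')\big).$$
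Here $1$ is the identity on $L-4$ legs, and $\eta,\eta'\in V^{\otimes4}$ are two nested cups with $X$ inserted in the inner one.

We have $\|\eta\|^2=t$. The three contractions of neighboring legs of $\eta$ are $Y,0,Y$ with $\|Y\|^2=n$. The Gram matrix of the three cups is tridiagonal, with diagonal entries $n$ and off-diagonal entries $1$. Hence $\|P_4\eta\|^2=t-2t/(t-2)\le\varepsilon d_4$, and likewise for $\eta'$. The squared Hilbert–Schmidt norm of $P_L(\eta\otimes1)$ is $\|P_4\eta\|^2d_L/d_4$. By Cauchy–Schwarz,
$$|\tau(Sh)|\le\varepsilon\|\operatorname{rot}S\|\le\varepsilon\sqrt s\,\|S\|_2.\tag{4.3}$$
In particular $\|h\|_2\le\varepsilon\sqrt s$.

**Step 2: $s\ge3+4\varepsilon$.** View $S\in\Xi$ with $\|S\|_2=1$ as a unit vector $\xi$ with $2L$ legs. Cut the legs into consecutive arcs $A,B,C,D$ of lengths $2,L-2,2,L-2$, so that $A\cup B$ and $B\cup C$ are the output legs of $\operatorname{rot}S$ and $S$. The four vectors $X_I\xi$ sum to zero, which implies
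$$\|X_{A\cup B}\xi\|^2+\|X_{B\cup C}\xi\|^2+\|X_{A\cup C}\xi\|^2=\sum_I\|X_I\xi\|^2.$$
The right side is $2\iota_2+2\iota_{L-2}$, since the reduced density matrix of $\xi$ on an arc of length $j<L$ is $P_j/d_j$. The second term on the left is $\iota_L+2\tau(SS^*h)$. The first is the same expression for $\operatorname{rot}S$.

Drop the third term and sum over an orthonormal basis of $\Xi$. With $w=1+\sum SS^*$, convexity and (4.1) give
$$-\tau(wh)\ge(\dim M-1)\,\varepsilon(1+4\varepsilon).\tag{4.4}$$

Suppose $s<\sigma:=3+4\varepsilon$. Then $1\in M$ is a sum of at most three minimal projections. Since $h\ne0$, the algebra $M$ is not a factor. So $M$ is $\mathbb C^2$, $\mathbb C^3$ or $M_2\oplus\mathbb C$.

In the first case $\Xi$ is spanned by an $S$ with eigenvalues $\sqrt{s-1}$ and $-1/\sqrt{s-1}$. Then $w=2+\frac{s-2}{\sqrt{s-1}}S$ and $\|\operatorname{rot}S\|=\sqrt{s-1}$. So (4.3) gives $|\tau(wh)|\le\varepsilon(s-2)$, contradicting (4.4).

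In the other cases, $w$ equals $l/p$ on a block $M_l$ whose minimal projections have trace $p$. Thus $\|w-\tau(w)\|_2^2$ is at most $3s-9$ or $9s-25$, respectively. Now (4.3) and (4.4) yield
$$4(\sigma-2)^2\le\sigma(3\sigma-9)\quad\text{or}\quad16(\sigma-2)^2\le\sigma(9\sigma-25).$$
Neither inequality has a real solution.

**Step 3: The smallest summand.** Let $Q\subseteq V_L$ have a projection $P$ of trace $1/s$, and put $y=1-\varepsilon s$. Since $nd_L/d_{L-1}\le t-1$, formula (4.2) gives $0\le b_Q\le y/s$. In particular $s\le1/\varepsilon$.

The value of $h$ on $Q$ has modulus at most $\sqrt{s-1}\,\|h\|_2\le\nu:=\varepsilon(s-\frac12)$. As $a_j$ is increasing, (4.2) shows
$$x:=a_Q-a_{L-2}\ge-\nu,\qquad a_{L-2}\ge a_2=1+\varepsilon.$$

By minimality of $L$, the space of intertwiners $V_2\to V_{L-2}\bar V_{L-2}$ is one-dimensional. So the partial trace of $PX_1P$ over the last two legs is a multiple of $P_{L-2}X_1P_{L-2}$. It follows that
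$$\tau_Q(X_1PX_{[1,L-2]})=\kappa b_Q,\qquad\kappa:=a_{L-2}/b_{L-2}.$$
With $q=e^\alpha$ we have $a_j\le q^2/(q^2-1)$ and $\varepsilon q^2\le b_j=\varepsilon d_{j+1}/d_{j-1}\le1$. Therefore
$$1\le\kappa\le\frac{t-1}{q^2-1}\le1+3\varepsilon.$$
The last inequality is equivalent to $q^{-2}+9/(t+2)\le1$, which holds because $q^2\ge6$ and $t\ge9$.

Now $a_Q=\tau_Q\big(X_1P(\kappa X_1+X_{[L-1,L]})\big)$. Cauchy–Schwarz gives
$$(1+\varepsilon+x)^2\le a_Q^2\le\frac ys\,(\kappa^2+2+2\varepsilon+2\kappa x).$$
The left side minus the right side is increasing for $x\ge-\nu$, because $1+\varepsilon-\nu=y+\frac32\varepsilon$ and $\kappa\le s$. So we may replace $x$ by $-\nu$. As $\frac52\varepsilon\le\nu<1$, we may then replace $\kappa$ by $1+3\varepsilon$ and obtain
$$(y+\tfrac32\varepsilon)^2\le\frac ys\,(3+9\varepsilon-2\varepsilon s).$$
This forces $y>0$ and $s(1+5\varepsilon-\varepsilon s)<3+9\varepsilon$. The left side is concave in $s$. At the endpoints $s=3+4\varepsilon$ and $s=1/\varepsilon$, it equals $3+10\varepsilon-4\varepsilon^2-16\varepsilon^3$ and $5$. Both values exceed $3+9\varepsilon$, a contradiction. ∎

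### 4.2. Six Legs

**Lemma 4.3.** *If $L=3$, then $PG=PU_n$.*

*Proof.* Put $N=n$ in the orthogonal case and $N=-n$ in the symplectic case. The Brauer algebra with parameter $N$ acts on $V^{\otimes3}$. Its transpositions $\sigma_1,\sigma_2$ act as flips, multiplied by $-1$ if $N<0$. As a $K$-module,
$$V_3=U_+\oplus U_-\oplus(U_0\otimes\mathbb C^2)\oplus V.$$
The first three terms are the traceless tensors of trivial, sign and standard type under $S_3$. The dimensions of $U_+,U_-,U_0$ are $n$ times $(N-1)(N+4)/6$, $(N-1)(N-2)/6$ and $(N^2-4)/3$. The four modules are irreducible and inequivalent, except that $U_+=0$ for $Sp_4$ and that $U_-$ splits into two inequivalent halves for $SO_6$.

For a subspace $U$, put $\Delta_l(U)=\frac1n\operatorname{tr}\big(P_U((N+1)\sigma_l-1)\big)$. The normalized trace of $\sigma_l$ on $V_2$ is $1/(N+1)$. Hence $\Delta_1$ and $\Delta_2$ vanish on all $G$-invariant subspaces of $V_3$. For a unit vector $\zeta\in\mathbb C^2$,
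$$\Delta_l(U_+)=2+\tfrac{(N^2-4)(N+3)}6,\qquad\Delta_l(U_-)=-\tfrac{(N^2-4)(N-1)}6,$$
$$\Delta_l(U_0\otimes\zeta)=\tfrac{N^2-4}3\big((N+1)\langle\zeta,\sigma_l\zeta\rangle-1\big),\qquad\Delta_l(V)=-2.$$
The last value follows from $\Delta_l(V_3)=0$. For $SO_6$, each half of $U_-$ contributes $-40/3$.

No nonzero submodule of $U_+\oplus U_-\oplus V$ has $\Delta_l=0$. So $V_3$ is the sum of two inequivalent irreducible $G$-modules, each containing one copy of $U_0$, and $\dim\Xi=1$. Let $Q\supseteq U_0\otimes\zeta$ be a summand not containing all of $U_-$. Then $y=\langle\zeta,\sigma_l\zeta\rangle$ is independent of $l$. Let $i,j\in\{0,1\}$ record whether $Q$ contains $U_+$ and $V$.

**Case 1: $K\ne Sp_4$.** Suppose first that $Q\cap U_-=0$. Then $P_Q$ is the compression to $V_3$ of
$$\sum_{g\in S_3}\big(\tfrac i6+\tfrac13\langle\zeta,g^{-1}\zeta\rangle\big)g+\mu E$$
for some $\mu$, where $E$ is the cup-cap on legs $1$ and $3$. So in the vector $P_Q-\tau(P_Q)P_3$ spanning $\Xi$, the reversal $R=\sigma_1\sigma_2\sigma_1$ has coefficient $\frac i6-\frac{2y}3$. The two $3$-cycles have coefficients $\frac{i-1}6\pm\frac{\sqrt{-3}}6\sqrt{1-4y^2}$.

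This vector is an eigenvector of $\operatorname{rot}$, which fixes $R$ and cyclically permutes $E$ and the $3$-cycles. If the eigenvalue is $1$, then $y=\pm\frac12$. Otherwise $y=i/4$. The equation $\Delta_l(Q)=0$ reads
$$(N^2-4)(N+1)(2y+1)=12(j-1)\quad\text{if }i=1,$$
$$(N^2-4)\big((N+1)y-1\big)=6j\quad\text{if }i=0.$$
For the allowed $N$ and $y$, the only solution is $i=j=1$, $y=-\frac12$.

If $Q$ contained half of $U_-$, the same vector would have a nonzero determinant component, which $\operatorname{rot}$ fixes. The imaginary parts of the coefficients of the $3$-cycles are unchanged, so $y=\pm\frac12$. Then $\Delta_l(Q)$ is not an integer, which is impossible.

**Case 2: $K=Sp_4$.** If $j=1$, the equation gives $y=-\frac12$. If $j=0$, then $Q\cong U_0$ has dimension $16$, and $\iota_Q=3$ is the ratio of the Casimir eigenvalues of $U_0$ and $V$. By (4.2), $a_Q=14/15$ and $b_Q=49/225$. This contradicts the Cauchy–Schwarz inequality $a_Q^2\le b_Q\iota_Q$.

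In both cases $y=-\frac12$, which determines $\mathbb C\zeta$. Thus only one decomposition of $V_3$ is possible, and it must be that of $K^*$. So $R$ is an intertwiner of $u\bar uu$, and $PG\subseteq PU_n$. Since $PG$ has positive dimension and acts irreducibly on $\mathfrak{su}_n$, equality holds. ∎

*Proof of Theorem 4.1.* Only $L=2$ remains. Then $\operatorname{End}_G(u\bar u)$ is the three-dimensional space $\operatorname{End}_K(V\otimes V)$. So the crossing, and with it every pairing, intertwines alternating words. Thus $PK\subseteq PG\subseteq PO_n$ in the orthogonal case, and $PG=PK$ in the symplectic case. ∎

## 5. Edges and Walls

Fix $H$ as in Theorem 4.1, with $H=K$ if $n=2$. The factors $v_x$ which we seek are usually not representations of $G$. We find them as bimodules, in the manner of [Os03, CHJP22].

### 5.1. Arrows

All Hilbert spaces are finite-dimensional. An *object* is a Hilbert space $E\ne0$ with a unitary representation of $G$ on $B(E)=E\otimes\bar E$ for which unit and multiplication are intertwiners. An *arrow* $\pi:E\to F$ is a Hilbert space $\mathsf H_\pi$ with a unitary representation on $E\otimes\mathsf H_\pi\otimes\bar F$ for which the actions of $B(E)$ and $B(F)$ are intertwiners. A map $T:\mathsf H_\pi\to\mathsf H_\rho$ is an *intertwiner* if $1\otimes T\otimes1$ is one.

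The relative tensor product defines $\pi\rho$ on $\mathsf H_\pi\otimes\mathsf H_\rho$, and conjugation defines $\bar\pi$. Arrows are semisimple, and the standard cups and caps are intertwiners. The arrows from $o:=\mathbb C$ to itself are the representations of $G$. Since derivations of $B(E)$ are inner, $\mathfrak k$ acts on each $E$, and hence on each $\mathsf H_\pi$. These operators $X_\pi$ respect products and intertwiners.

If $\alpha:E\to E$ has space $B(V)$, with unit and multiplication intertwiners, then $E\otimes V$ is an object. So $\alpha=e\bar e$ for an arrow $e:E\to E\otimes V$ with space $V$.

A *dot* is a one-dimensional arrow. An *edge* is an arrow $e$ on the $\mathfrak k$-module $V$ whose alternating words have the same intertwiners as those of $H$. Thus $u$ is an edge, and so are conjugates of edges and products of edges with dots. The category $\mathcal A_e$ generated by $e\bar e$ is a copy of $\operatorname{Rep}PH$.

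We say that $\alpha:E\to E$ *passes through* $\pi\ne0$ *to* $\alpha'$ if $\mathsf H_\alpha=\mathsf H_{\alpha'}$ and the flip $\alpha\pi\to\pi\alpha'$ is an intertwiner. If $\alpha'=\alpha$, we say that $\alpha$ and $\pi$ *commute*.

**Lemma 5.1.**

*(a) $\alpha$ passes through $\pi$ to $\alpha'$ if and only if $\alpha'$ passes through $\bar\pi$ to $\alpha$, if and only if $y\mapsto1_\pi\otimes y$ is an intertwiner $\alpha\to\pi\alpha'\bar\pi$. The same then holds for all nonzero subarrows of $\pi$. The arrow $\alpha'$ is unique, and passing preserves products, subarrows, intertwiners and the action of $\mathfrak k$.*

*(b) $\alpha$ passes through $\pi$ if and only if it commutes with $\pi\bar\pi$. If it passes through a product, it passes successively through the factors.*

*(c) If $e$ is an edge and $e\bar e$ passes through $\pi$, the result is $e'\bar e'$ for an edge $e'$. For any such $e'$ there is an arrow $\pi'$ on $\mathsf H_\pi$ making the flip $e\pi'\to\pi e'$ an intertwiner. Then $\bar ee$ passes through $\pi'$ to $\bar e'e'$, and $\pi'$ is an edge if $\pi$ is.*

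*Proof.* (a) The three maps are related by rotations and adjoints. The other claims follow from naturality of the flip and by taking partial traces over $\pi$.

(b) One direction follows from (a). Conversely, the flip $\alpha\pi\bar\pi\to\pi\bar\pi\alpha$ rotates to a multiple of the projection of $\bar\pi\alpha\pi$ onto $1\otimes\mathsf H_\alpha$. Its range is $\alpha'$. For $\pi=\pi_1\pi_2$, use $\pi_1\bar\pi_1\subseteq\pi\bar\pi$ and $\pi_2\subseteq\bar\pi_1\pi$.

(c) The edge $e'$ exists by (a) and the factorization above. The flip $e\bar e\pi\to\pi e'\bar e'$ rotates to a multiple of the projection of $\bar e\pi e'$ onto $1\otimes\mathsf H_\pi$. Let $\pi'$ be its range. The inclusion of $\pi'$ rotates to the required flip. Its rotations show that $\bar ee$ passes through $\pi'$ to $\bar e'e'$, and that $\pi\bar\pi$ passes through $e$ to $\pi'\bar\pi'$. ∎

### 5.2. Rigidity

For a large representation $\lambda$ of $H$, let $C_\lambda\subseteq B(\mathsf H_\lambda)$ be the sum of the one-dimensional subrepresentations of $\lambda\bar\lambda$. It is $\mathbb C1$, unless $H=O_n$ and $\lambda$ splits over $SO_n$. In that case it is $\mathbb C1+\mathbb C\theta$, where $\theta$ is the difference of the two projections. For $0\neq X\in\mathfrak k$, the operator $X_\lambda$ commutes with $C_\lambda$, is orthogonal to it, and is annihilated by none of its nonzero elements.

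**Lemma 5.2.** *Let $b$ be a large representation of $PH$.*

*(a) $b$ generates $\operatorname{Rep}PH$.*

*(b) There is an intertwiner $\phi:b\bar b\to v\bar v$ with $\phi(X_b)=X$ for all $X\in\mathfrak k$, and with $\phi(\theta X_b)=0$ if $\theta$ is present.*

*(c) The only action of $PH$ on the algebra $M_n$ which extends conjugation by $K$ is $v\bar v$, except that there is exactly one more if $H=K^*$.*

*Proof.* Suppose $PH$ is classical. Then (a) holds because every nontrivial closed normal subgroup contains the identity component. For (b), take a multiple of the adjoint of the differential of $b$. It kills $\theta X_b$ because $\det\otimes\Lambda^2V\not\cong\Lambda^2V$ for even $n\ge6$. Part (c) holds because $PK$ has trivial centralizer in $PU_n$, and $PU_n$ has exactly one nontrivial automorphism fixing $PK$ pointwise.

Let $H=K^+$. Part (a) follows from the fusion rules. The partial trace of $X_{V_j}$ onto the first leg is a multiple of $X$, by $K$-equivariance. It is nonzero since $a_j>0$, which proves (b).

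In (c), the traceless matrices must carry $V_2$ for dimension reasons. Choose an isomorphism with the standard $V_2$ which preserves the form $\tau(xy)$, where $\tau=\frac1n\operatorname{tr}$. The space of intertwiners $V_2V_2\to V_2$ is one-dimensional, so the traceless parts of the two products differ by a scalar $\kappa$. Associativity gives $(1-\kappa^2)(\tau(xy)w-\tau(yw)x)=0$ for traceless $x,y,w$. So $\kappa=\pm1$. After a change of sign, the isomorphism extends to an automorphism of $M_n$ commuting with $K$, which is the identity. ∎

Say that $\pi$ *avoids* an edge $e$ with the same source if $\pi\bar\pi$ contains no large member of $\mathcal A_e$. By Frobenius reciprocity,
$$\operatorname{End}(\lambda\pi)\subseteq C_\lambda\otimes B(\mathsf H_\pi)\tag{5.1}$$
for every large subarrow $\lambda$ of an alternating word ending in $\bar e$. The mirror statement holds as well.

**Lemma 5.3.** *Let $\pi$ avoid $e$, and let $\bar\pi$ avoid $f$. Suppose $\mu\bar\mu\in\mathcal A_f$ and $\pi\mu$ does not avoid $e$. Then some $e'\bar e'$ passes through a nonzero subarrow of $\pi$ to $f\bar f$. Here either $e'=e$, or $\bar ee$ passes through $\bar e$ to $e'\bar e'$.*

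*Proof.* There is a nonzero intertwiner $T:a\pi\to\rho b$, with $a\in\mathcal A_e$ large and with $b\in\mathcal A_f$ and $\rho\subseteq\pi$ irreducible. Rotate it to an invariant vector $\xi$ of $\rho b\bar\pi\bar a$.

The reduced density matrix of $\xi$ on two cyclically neighboring factors is an intertwiner, to which (5.1) applies. So $X_b\xi$ and $X_{\bar a}\xi$ are both orthogonal to $X_\rho\xi$ and $X_{\bar\pi}\xi$. The four vectors sum to zero. Hence $(X_{\bar a}+X_b)\xi=0$, that is,
$$T(X_a\otimes1)=(1\otimes X_b)T.$$
For $X\neq0$ the left side is nonzero, by (5.1) applied to $T^*T$. So $b$ is large.

By (5.1), $TT^*=\kappa1+S\otimes\theta$ with $\kappa>0$, the second term being absent if $\theta$ is. Therefore the intertwiner
$$a\bar a\to\rho f\bar f\bar\rho,\qquad y\mapsto(\mathrm{id}\otimes\phi)\big(T(y\otimes1)T^*\big)$$
sends $X_a$ to $\kappa1\otimes X$.

Let $B$ be the largest subarrow of $\rho f\bar f\bar\rho=B(\mathsf H_\rho)\otimes M_n$ belonging to $\mathcal A_e$. It is a subalgebra containing $1\otimes\mathfrak k$, and hence $1\otimes M_n$. So $B=B_0\otimes M_n$. Taking the partial trace shows that $B_0$ is a subarrow of $\rho\bar\rho$ in $\mathcal A_e$, and thus a sum of dots.

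If $H\ne O_n$, this means $B_0=\mathbb C$. If $H=O_n$, then $PO_n$ acts on $B$ by automorphisms, and $X$ acts as $\operatorname{ad}(1\otimes X)$. So $1\otimes\mathfrak k$ is invariant modulo the center of $B$. Taking commutators shows that it is invariant.

In all cases $1\otimes M_n$ is a subarrow in $\mathcal A_e$. By Lemma 5.1(a) it passes through $\rho$ to $f\bar f$. By Lemma 5.2(c) it is $e\bar e$, or it is the second action for $H=K^*$. In the latter case $\bar ee$ commutes with itself, so it passes through $\bar e$ to some $e'\bar e'\in\mathcal A_e$. This is not $e\bar e$, because a $3$-cycle is not an intertwiner of $K^*$. So it is the second action. ∎

### 5.3. Walls

A *path* is a composable sequence of edges and dots. Two paths are *homotopic* if they are related by the following moves and their inverses:

- Replace edges $ef$ by edges $f'e'$ if the flip $ef\to f'e'$ is an intertwiner.
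- Delete $e\bar e$ or a trivial dot.
- Multiply a dot into a neighboring term.

The homotopy classes $[\pi]$ form a groupoid. Every move is implemented by a pairing, and compositions of pairings are nonzero. Thus *homotopic paths have a common nonzero subarrow*.

A *flag* $(g,e)$ consists of a class $g$ starting at $o$ and an edge $e$ starting where $g$ ends. Its *reverse* is $(g[e],\bar e)$. It is *parallel* to $(g[\pi],e')$ if $e\bar e$ passes through the path $\pi$ to $e'\bar e'$. This is an equivalence relation. It is compatible with reversal, by Lemma 5.1(c) applied to each term of $\pi$.

A *wall* is the union of a parallel class and its reverse. Each edge of a path starting at $g$ defines a flag, whose wall it *crosses*. Distinct walls are *adjacent* if they contain flags $(g,e),(g,f)$ such that $e\bar e$ and $f\bar f$ commute. If $H=K$ or $H=O_n$, every flag is parallel to its reverse, since all permutations are intertwiners of $H$.

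**Lemma 5.4.**

*(a) Flags $(g,e),(g,f)$ are parallel if and only if $e\bar e=f\bar f$. Then $f=e\gamma$ for a dot $\gamma$.*

*(b) If $(g,e),(g,f)$ lie in adjacent walls, then $e\bar e$ and $f\bar f$ commute. Consecutive edges crossing adjacent walls can be exchanged by a move which preserves their parallel classes.*

*(c) If $e\bar e$ passes through a path starting at $g$, every wall it crosses is equal or adjacent to that of $(g,e)$.*

*Proof.* (a) A null-homotopic path contains the trivial arrow. Apply Lemma 5.1(a) and (c).

(b) Suppose $e\bar e$ and $f\bar f$ commute. Then $f\bar f$ passes through $e$, and the result commutes with $\bar ee$. So we may choose commuting representatives in any prescribed parallel classes of the two walls. Any other two representatives with a common first entry are reached along homotopic paths. Both therefore pass through one common subarrow, which preserves commutation. The exchange is a rotation of the flip in Lemma 5.1(c).

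(c) This is Lemma 5.1(b). ∎

A *run* is a nonempty path of edges $e_1\cdots e_j$ with $\bar e_ie_i=e_{i+1}\bar e_{i+1}$. It crosses a single wall. By moving dots it becomes an alternating word in $e_1,\bar e_1$ followed by a dot. So its subarrows are the subrepresentations of $v^{\otimes j}$.

**Proposition 5.5.** *Let $\pi_1,\dots,\pi_r$ be consecutive runs starting at $g$, whose walls form a reduced word $x_1\dots x_r$. Let $\lambda_i\subseteq\pi_i$ be large, and put $\lambda=\lambda_1\cdots\lambda_r$.*

*(a) If $r\ge1$, no nonzero subarrow of $\lambda$ avoids the first edge of $\pi_1$. In particular, $\lambda$ contains no dot.*

*(b) If $e\bar e$ passes through a nonzero subarrow of $\lambda$, it passes through $\pi_1\cdots\pi_r$ with the same result.*

*(c) If $(g,e)$ lies in a wall $x$ and $xx_1\dots x_r$ is reduced, then $\lambda$ avoids $e$.*

*Proof.* We use induction on $r$, the case $r=0$ being trivial.

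(a) Let $P$ be the projection onto a nonzero $\rho\subseteq\lambda$. By (c) for $r-1$ and (5.1), we have $P(X_{\lambda_1}\otimes1)P\ne0$ for $X\neq0$. So the intertwiner $y\mapsto P(y\otimes1)P$ from $\lambda_1\bar\lambda_1$ to $\rho\bar\rho$ is nonzero on a large summand.

(b) Let $e\bar e$ pass through $\rho$. It commutes with $\rho\bar\rho$, and hence with $\pi_1\bar\pi_1$ by (a) and Lemma 5.2(a). So it passes through $\pi_1$. The result passes through $\bar\lambda_1\rho$, which has a subarrow in common with $\lambda_2\cdots\lambda_r$. Apply (b) for $r-1$.

(c) Put $\pi=\lambda_1\cdots\lambda_{r-1}$, and let $f$ be the first edge of $\pi_r$. By induction $\pi$ avoids $e$ and $\bar\pi$ avoids $f$. If the claim fails, Lemma 5.3 gives a flag $(g,e')$ in $x$ such that $e'\bar e'$ passes through a subarrow of $\pi$ to $f\bar f$. By (b) it passes through $\pi_1\cdots\pi_{r-1}$. So $x=x_r$, and all letters in between are equal or adjacent to $x$. This contradicts reducedness. ∎

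## 6. Classification [Main Theorem 2, Corollary]

Put $z=[u]$. If $H=O_n$, let $\delta_e\in\mathcal A_e$ denote the determinant and put $\delta=[\delta_u]$. Otherwise put $\delta=1$. The group $\Gamma=\langle z,\delta\rangle$ acts on walls from the left. Let $x_0$ be the wall of $(1,u)$, and $\mathcal X=\Gamma x_0$.

**Lemma 6.1.** *These data form a wall system $\mathfrak w$, with $\delta\ne1$ if $H=O_n$. If $\delta=1$, they are the data of some $I_D$ with $D$ a semigroup, or of some $S_{m,k}$ with $k\in2m\mathbb N_0$.*

*Proof.* Let $H=O_n$. A nontrivial dot is not null-homotopic, so $\delta\ne1$. The element $g[\delta_e]g^{-1}$ is constant on parallel classes, so it depends only on the wall $x$ of $(g,e)$. Call it $\delta_x$. Then $\delta_{gx}=g\delta_xg^{-1}$, so the stabilizer of $x_0$ centralizes $\delta$. If $f\bar f$ commutes with $e\bar e$, it commutes with $\delta_e$, so $\delta_x$ fixes the wall of $(g,f)$. This proves (W1).

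For a path from $o$, multiply the generators $s_x$ of the walls in $\mathcal X$ which it crosses. The product is invariant under the moves and gives the map $c$ in (W2). By Lemma 5.4(c), if a wall $x\in\mathcal X$ has flags at $g_1$ and at $g_2$, then $c(g_1)^{-1}c(g_2)\in W(x)$. Equal or adjacent walls have flags at a common class, so (W3) follows.

Now let $\delta=1$, so that $c(z^d)=s_0\cdots s_{d-1}$. We compute in the abelianization of $W$. Suppose $\mathcal X=\mathbb Z$ and $d>0$ is adjacent to $0$. By (W3), every $0<j<d$ is adjacent to $0$ or to $d$. This says that the positive non-neighbors of $0$ form a semigroup. If $|\mathcal X|=m<\infty$, then (W3) for $z^m$ shows that $\mathcal X$ is complete, and (W2) shows that $z^k=1$ implies $2m\mid k$. ∎

Call a path from $o$ to $o$ *admissible* if it satisfies three conditions:

- Its class lies in $\Gamma$.
- It crosses only walls in $\mathcal X$.
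- At any two successive crossings of one wall, the second flag is parallel to the reverse of the first.

**Proposition 6.2.** *Assume that $H\ne K$ or that $n$ is even. If all words in $u,\bar u$ are admissible, then $G=G(H;\mathfrak w)$.*

*Proof.* For an admissible path $\pi$ crossing $x_1,\dots,x_l$, define the representation $\hat\pi=v_{x_1}\cdots v_{x_l}[\pi]$ of $\mathbb W$. Both $\pi$ and $\hat\pi$ act on $V^{\otimes l}$. If $\pi$ is a word in $u,\bar u$, then $\hat\pi$ is the same word in $vz$ and its conjugate. So it suffices to show that $\pi$ and $\hat\pi$ have the same invariant vectors.

We use induction on $l$. If $l=0$, then $\pi$ is a dot, which is trivial exactly when $[\pi]=1$.

Let $l>0$ and absorb all dots into edges. The exchanges of Lemma 5.4(b) preserve admissibility, and the same flips implement them on $\hat\pi$. Use them to minimize the number of maximal segments crossing a single wall. The walls of these segments then form a reduced word. By admissibility and Lemma 5.4(a), the segments are runs.

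Decompose each run into irreducible representations of $H$. This decomposes $\pi$ and $\hat\pi$ simultaneously. A summand with only large factors has no invariant vectors on either side, by Proposition 5.5(a) and Lemma 3.1.

In any other summand, some run contributes a one-dimensional factor. Let $x$ be its wall. Under the assumption on $H$, odd powers of $v$ have no one-dimensional subrepresentation. So the run has the form $(e\bar e)^j\gamma$, and the factor is $\gamma$ or, for $H=O_n$, possibly $\delta_e\gamma$. Replace the run by this factor to obtain a shorter path $\pi'$.

In the first case the class and the remaining walls do not change. In the second case the class and all later walls are multiplied by $\delta_x$. In $\hat\pi$, moving $\det v_x=\delta_x$ to the right has exactly the same effect. So one and the same linear map embeds $\pi'$ in $\pi$ and $\hat\pi'$ in $\hat\pi$, and its range contains the summand. The path $\pi'$ is admissible, since the deleted run has even length and the last condition is vacuous for $O_n$. The induction hypothesis finishes the proof. ∎

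*Proof of Main Theorem 2.*

**Case 1: $H=K=SO_n$ with $n$ odd.** The vector representation $v$ of $PG=SO_n$ is a representation of $G$, and $v\bar v=u\bar u$. So $u=v\zeta$ with $\zeta$ group-like. Put $v_i=\zeta^iv\zeta^{-i}$. Let $k$ be the order of $\zeta$ and $m$ the period of $(v_i)$, with $0$ standing for infinity. Let $D$ consist of the residues $d$ for which $v_0$ and $v_d$ do not commute. These data give a surjection $\mathcal O(\mathbb W)\to\mathcal O(G)$.

By Lemma 5.4, the walls of $(1,v_i)$ and $(1,v_j)$ are equal or adjacent exactly when the vertices $i,j$ are. Every large representation of the $i$-th factor lies in a null-homotopic run $(v_i\bar v_i)^l$. By Proposition 5.5(a), no nontrivial irreducible representation of $\mathbb W$ acquires an invariant vector. So $G=G(SO_n;m,k,D)$.

**Case 2: Case 1 does not apply, and $H\in\{K,O_n\}$, or $\mathcal X$ is infinite, or $(z^m,u)$ is parallel to the reverse of $(1,u)$ for $m=|\mathcal X|$.** All words in $u,\bar u$ are then admissible. For $H\in\{K,O_n\}$ this is automatic. Otherwise, view the word as a walk on $\mathbb Z$. Two successive crossings of a wall either traverse one interval $[i,i+1]$ in opposite directions, or traverse two intervals at distance $m$ in the same direction. Both are allowed. By Proposition 6.2 and Lemma 6.1, $G$ belongs to Family 1 or 4.

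**Case 3: All remaining cases.** Now $H\in\{K^*,K^+\}$, $n\ge3$, $m=|\mathcal X|$ is finite, and $(z^m,u)$ is parallel to $(1,u)$. So $u\bar u$ passes through a subarrow of $u^m$ to $u\bar u$. The path $u^m$ crosses distinct walls, so Proposition 5.5(b) shows that $u\bar u$ commutes with $u^m$. In particular it commutes with itself, whence $H=K^*$.

The flip $u\bar u\,u^m\to u^m\,u\bar u$ is a pair partition with neutral blocks, one of which has color sum $\pm m$ between its legs. By Section 2.2 it generates some $\mathcal S_w$ with $w\mid m$, which contains $\mathcal S_m$. By Schur–Weyl duality for each factor $SU_n$, the easy quantum group of $\mathcal S_m$ is $S_{m,0}(SU_n)$. Thus $G\subseteq S_{m,0}(SU_n)$.

For $0\le i<m$, the representation $v_i\bar v_i\subseteq u^{i+1}\bar u^{i+1}$ passes through $u^i$ to $u\bar u$. So on $G$ it equals $e_i\bar e_i$ for a flag $(1,e_i)$ in $z^ix_0$. These walls are distinct. By Proposition 5.5(a), the map $\mathcal O(PU_n^m)\to\mathcal O(G)$ is injective.

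For every irreducible representation $\pi$ of $S_{m,0}(SU_n)$, the product $\pi\bar\pi$ factors through $PU_n^m$. Hence $\pi$ remains irreducible on $G$. So $G$ is determined by the one-dimensional representations which become trivial. The one-dimensional representations of $S_{m,0}(SU_n)$ are the $z^j$ with $nm\mid j$, because each factor $SU_n$ must occur with total degree divisible by $n$. Therefore $G=S_{m,k}(SU_n)$ for some $k\in nm\mathbb N_0$. ∎

*Proof of the Corollary.* (a) Take $K=SO_n$ for odd $n$ and $K=Sp_n$ for even $n$. If $SU_n\subseteq G$, then $PU_n\subseteq PG$, which leaves $H=K^*,K^+,SU_n$. The $S_{m,k}(K^*)$ and $S_{m,k}(K^+)$ do not contain $SU_n$, because the cup-cap defined by $J$ on the outer legs of $u^{m+1}$ is one of their intertwiners.

For $I_D(K^*)$ and $I_D(K^+)$, the reduction in Proposition 6.2 uses only flips and invariants of alternating runs. So their invariants are spanned by pairings with neutral blocks. They are therefore easy and contain $U_n$, as does $S_{m,0}(SU_n)$. For $k>0$, the quantum group $S_{m,k}(SU_n)$ contains $SU_n$ but not $U_n$, since $u^k$ has an invariant vector.

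(b) Subsemigroups of $\mathbb N$ are finitely generated, so Families 1 and 2 are countable. For odd $n$, the $I_D(SO_n)$ with arbitrary $D\subseteq\mathbb N$ contain all scalars, and hence $O_n$.

Let $n$ be even. Let $C$ be generated by involutions $a_1,\dots,a_4$ subject to $[a_i,a_{i+1}]=1$ for $i\le3$. Let $N_0$ be the kernel of
$$C\to\langle a_1,a_3\rangle\times\langle a_2,a_4\rangle=D_\infty\times D_\infty.$$
This map is injective on $\langle a_1,a_2,a_3\rangle$ and on $\langle a_2,a_3,a_4\rangle$. So for each normal subgroup $N\subseteq N_0$ of $C$, we can form the HNN extension $\Gamma$ of $C/N$ with $za_iz^{-1}=a_{i+1}$.

Put $\delta=a_3$ and $\mathcal X=\Gamma/\langle a_2,a_3,a_4\rangle$, with no adjacencies. Then (W1) is clear. The set $\mathcal X$ is the edge set of the Bass–Serre tree. Reading off the edges on the path from the base vertex to its translate by $g$ defines $c(g)$, and (W2) and (W3) follow. The assignment $z\mapsto1$, $a_i\mapsto\det$ shows that $O_n\subseteq G(O_n;\mathfrak w)$. Different $N$ give non-isomorphic wall systems.

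Finally, $C$ maps onto $\mathbb Z_2*(\mathbb Z_2\times\mathbb Z_2)$, so it has continuum many normal subgroups $N'$ [Gri84]. The map $N'\mapsto N'\cap N_0$ has countable fibers, since all subgroups of $D_\infty\times D_\infty$ are finitely generated. So there are continuum many $N$. ∎

## 7. Concluding Remarks

### 7.1. Comparison with Earlier Research

The quantum groups of [MaWe18, MaWe19] are the $I_D(K^+)$, $I_D(K^*)$ and $S_{m,0}(SU_n)$. Lemma 6.1 shows that their semigroup condition is the cyclic case of (W3). The crossed product model of the last series is due to Banica and Bichon [BaBi17]. Mang [Ma22] described easy half-liberations by wreath graph products, and the construction in Section 1 adapts this idea. Further easy quantum groups above $O_n$ appear in [TaWe15, MaWe19b]. Without the assumption of easiness, the closest earlier result we know is the maximality of $O_n$ in $O_n^*$ [BBCC13].

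The space $\Xi$ and its rotation are familiar from Jones's work on planar algebras [Jo12]. Playing a continuous symmetry against maximally mixed marginals was suggested by the Eastin–Knill theorem [EaKn09]. The walls of Section 5 imitate the hyperplanes of special cube complexes [HaWi08].

### 7.2. Further Questions

1. We do not classify the quantum groups above $SO_2$ and $SO_4$, whose Lie algebras are not simple, nor those above $O_2$ and $O_4$. For $O_4$, Lemma 5.2(b) fails.
2. Lemma 4.2 uses only a nonscalar one-parameter subgroup of $G$. Is there a classification above every irreducible connected simple subgroup of $U_n$? It would first require an analysis of the cases $L=2$ and $L=3$.

## References

- [Ba96] T. Banica, Théorie des représentations du groupe quantique compact libre O(n), C. R. Acad. Sci. Paris 322 (1996).
- [BaBi17] T. Banica, J. Bichon, Matrix models for noncommutative algebraic manifolds, J. Lond. Math. Soc. 95 (2017).
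- [BBCC13] T. Banica, J. Bichon, B. Collins, S. Curran, A maximality result for orthogonal quantum groups, Comm. Algebra 41 (2013).
- [BaVe10] T. Banica, R. Vergnioux, Invariants of the half-liberated orthogonal group, Ann. Inst. Fourier 60 (2010).
- [CaFi17] M. Caspers, P. Fima, Graph products of operator algebras, J. Noncommut. Geom. 11 (2017).
- [CHJP22] Q. Chen, R. Hernández Palomares, C. Jones, D. Penneys, Q-system completion for C\* 2-categories, J. Funct. Anal. 283 (2022).
- [EaKn09] B. Eastin, E. Knill, Restrictions on transversal encoded quantum gate sets, Phys. Rev. Lett. 102 (2009).
- [Gri84] R. Grigorchuk, Degrees of growth of finitely generated groups and the theory of invariant means, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).
- [HaWi08] F. Haglund, D. Wise, Special cube complexes, Geom. Funct. Anal. 17 (2008).
- [Jo12] V. Jones, Quadratic tangles in planar algebras, Duke Math. J. 161 (2012).
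- [Ma22] A. Mang, Classification and homological invariants of compact quantum groups of combinatorial type, dissertation, Saarland University, 2022.
- [MaWe18] A. Mang, M. Weber, Categories of two-colored pair partitions, Part I, arXiv:1809.06948.
- [MaWe19] A. Mang, M. Weber, Categories of two-colored pair partitions, Part II, arXiv:1901.03266.
- [MaWe19b] A. Mang, M. Weber, Non-hyperoctahedral categories of two-colored partitions, Part I, arXiv:1907.11417.
- [Os03] V. Ostrik, Module categories, weak Hopf algebras and modular invariants, Transform. Groups 8 (2003).
- [TaWe15] P. Tarrago, M. Weber, Unitary easy quantum groups: the free case and the group case, arXiv:1512.00195.
- [We46] H. Weyl, The Classical Groups, 2nd ed., Princeton, 1946.
- [Wo88] S. L. Woronowicz, Tannaka–Krein duality for compact matrix pseudogroups. Twisted SU(N) groups, Invent. Math. 93 (1988).
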